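\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,xspace}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\shoi}{\ensuremath{\mathcal{SHOI}}\xspace}
\newcommand{\shiq}{\ensuremath{\mathcal{SHIQ}}\xspace}
\newcommand{\PT}{\textsc{PTime}\xspace}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Tr}{\mathbf{T}}
\newcommand{\supp}{\mathsf{supp}}

\title{A Complexity Dichotomy for Reasoning with Individuals
  in the Description Logic \shoi}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Once the terminology and the query are fixed, Abox reasoning is tractable in
some cases and coNP-complete in others. We prove that nothing else can happen
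for the description logic \shoi and unions of conjunctive queries, in which
transitive roles may occur freely. The corresponding statement was known for
$\mathcal{ALCHI}$, and it is known to fail in the presence of functional roles.
The same proof shows that every problem in guarded monotone SNP is in \PT or
NP-complete, and hence gives a dichotomy for ontologies in the guarded and
guarded negation fragments. Both results come from a hardness theorem for
constraint problems whose variables are the cells of a simplicial complex.
\end{abstract}

\section{Motivation}

A description logic (DL) knowledge base combines a Tbox, which acts as a schema,
with an Abox, which holds the data. When Horrocks, Sattler and Tobies gave their
tableau algorithm for \shiq Aboxes~\cite{HST}, they pointed out that the Abox
may be far larger than the Tbox, and that tractability would then be a serious
concern. The worst case is now well understood: conjunctive query entailment in
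\shiq is coNP-complete in the size of the Abox~\cite{GLHS}. An application,
however, has one particular Tbox and one particular query, and the worst case
says little about these. Which such pairs are tractable? Is each of the others
coNP-hard?

Lutz and Wolter~\cite{LW} began the systematic study of these questions. They
showed that, with functional roles and unique names, there is no dichotomy
between \PT and coNP-completeness unless $\PT=\mathrm{NP}$. Bienvenu, ten Cate,
Lutz and Wolter~\cite{BCLW} showed that $\mathcal{ALCHI}$ Tboxes with unions of
conjunctive queries (UCQs) define the complements of the problems in Feder and
Vardi's logic MMSNP. These problems ask whether the elements of a structure can
be coloured so that finitely many patterns are avoided. MMSNP has a
dichotomy~\cite{FV,Kun,BMM}, which rests on the dichotomy of Bulatov and Zhuk for
finite constraint satisfaction problems (CSPs)~\cite{Bul,Zhuk}.

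Two natural cases are not covered by this argument. The first is that of
transitive roles, the feature that gives the logics of the $\mathcal{S}$ family
their name. They can be eliminated for atomic queries, but with UCQs they lead
outside MMSNP~\cite{BCLW}. The second is that of relations of higher arity, as
they occur in database schemas. Guarded ontologies correspond to \emph{guarded
monotone SNP} (GMSNP), which has the same expressive power as the logic MMSNP$_2$
of~\cite{Mad}. Here facts are coloured as well as elements. Whether GMSNP has a
dichotomy was left open in~\cite{BCLW}. Dichotomies are known for some guarded
ontologies of small depth~\cite{HLPW}, for orientation problems with forbidden
tournaments~\cite{BG}, and for certain edge-colouring problems~\cite{BMP}. To our
knowledge, both general questions have remained open.

The two cases are closely related. Two transitive roles may define two
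equivalence relations, and an individual then behaves like an edge between two
equivalence classes. Colouring individuals thus amounts to colouring edges. In
both cases it is easy to reduce the problem to a finite CSP. The difficulty is
the converse reduction, since assembling constraints can create unintended copies
of the forbidden patterns. For MMSNP this is prevented by using structures of
large girth. No comparable polynomial-time construction has been available when
edges carry the colours.

In this paper we prove both dichotomies. For every \shoi Tbox and every UCQ,
query evaluation is in \PT or coNP-complete, and every GMSNP problem is in \PT or
NP-complete (Theorem~\ref{thm:main}). As in~\cite{HST}, names are not assumed to
be unique, and Aboxes may contain inequalities.

The proof uses several known ideas. Taking orbits as the values of a finite CSP
follows Bodirsky and Mottet~\cite{BM}. Making polymorphisms independent of
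position by Ramsey's theorem follows Kolmogorov, Rol\'inek and
Takhanov~\cite{KRT}. Ramsey structures replace expanders, and prescribed colours
are enforced by gadgets, as in~\cite{BMM,BMP}. Lemma~\ref{lem:ramsey} is a
variant of the iterated partite construction of Hubi\v{c}ka and
Ne\v{s}et\v{r}il~\cite{HN}, and the final reduction has the usual long-code
form~\cite{BBKO}. The new steps are a gadget that enforces values up to local
symmetries (Lemma~\ref{lem:control}), a way of finding the cell around which a
hard instance must be built (Lemma~\ref{lem:pin}), and their combination in
Lemma~\ref{lem:hard}.

\section{Preliminaries}

We introduce \shoi and its query evaluation problem, reduce this problem to one
about forbidden patterns, and state the known results that we use.

\begin{definition}
A \emph{role} is a role name or its inverse. A \emph{role hierarchy}
$\mathcal{R}$ is a finite set of inclusions between roles, together with a set of
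role names declared transitive. We write $\sqsubseteq^*$ for the least preorder
that contains these inclusions and is compatible with inverses.
\shoi-\emph{concepts} are built from concept names and nominals $\{o\}$ using
$\neg$, $\sqcap$ and $\forall R.C$. A \emph{terminology} $\mathcal{T}$ is a
finite set of concept inclusions. The semantics is the usual one.

An \emph{ontology-mediated query} is a tuple
$Q=(\mathcal{T},\mathcal{R},\mathcal{C},q)$, where $\mathcal{C}$ is a finite set
of concepts and $q(\bar x)$ is a UCQ with atoms $C(x)$ and $R(x,y)$. An
\emph{Abox for} $Q$ is a finite set of assertions $a:C$, $(a,b):R$ and
$a\not\doteq b$, where $C\in\mathcal{C}$ and $R$ is any role of $Q$. Its
individual names do not occur in $Q$, so nominals are referred to by assertions
$a:\{o\}$. The \emph{evaluation problem} for $Q$ asks, given an Abox $\A$ and
individual names $\bar a$, whether $q(\bar a)$ holds in every model of
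$\mathcal{T}$, $\mathcal{R}$ and $\A$.
\end{definition}

\begin{definition}
A \emph{pattern problem} $\Pi$ has a finite relational signature and a role
hierarchy on its binary symbols. The \emph{closure} $\A^+$ of a structure $\A$ is
its least extension that satisfies the inclusions and transitivity declarations.
A structure is \emph{closed} if it equals its closure.

Some symbols that do not occur in the hierarchy are \emph{markable}. A
\emph{marking} assigns one of finitely many \emph{marks} to every element and to
every fact with a markable symbol. Finally, $\Pi$ has a finite set $\F$ of finite
marked structures, its \emph{patterns}. A finite structure $\A$ is
\emph{accepted} if it has a marking for which no pattern has a mark-preserving
homomorphism to $\A^+$.
\end{definition}

Every pattern problem is in NP. Those with an empty role hierarchy are the
problems of MMSNP$_2$.

\begin{lemma}\label{lem:omq}
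For every ontology-mediated query $Q$, the complement of its evaluation problem
is polynomially equivalent to a pattern problem.
\end{lemma}

\begin{proof}
We may assume that $q$ is Boolean. Otherwise, add fresh nominals $\{o_i\}$ to
$\mathcal{C}$, add the atoms $\{o_i\}(x_i)$ to $q$, and quantify $\bar x$. An old
instance is reduced to a new one by asserting $a_i:\{o_i\}$. For the converse,
merge all individuals asserted to be $o_i$ into one individual $a_i$, which is
fresh if there are none, and drop these assertions.

Let $\mathsf{sub}$ contain the subconcepts of $Q$ and their negations, where
$\neg\neg C$ is identified with $C$. We regard Aboxes and models as structures
with a unary symbol for each member of $\mathsf{sub}$, and we treat $\not\doteq$
as a binary symbol. Suppose that a model $M_a$ of $\mathcal{T}$ and $\mathcal{R}$
with a distinguished element $m_a$ is given for each individual $a$ of $\A$. Form
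the disjoint union of the $M_a$, identify $a$ with $m_a$, and add the facts of
$\A^+$. Call the result $U$. Next identify, for each nominal, all elements that
carry it, and take the closure. Call the result $\hat U$. Let $q^*$ be the union
of $q$ and the Boolean queries
\[
C(x)\wedge(\neg C)(x),\qquad
(\forall R.C)(x)\wedge R(x,y)\wedge(\neg C)(y),\qquad x\not\doteq x,
\]
for concepts in $\mathsf{sub}$. If $q^*$ has no match in $\hat U$, then an
induction on concepts shows that each unary symbol of $\hat U$ has its intended
meaning. So $\hat U$ is a model of $\mathcal{T}$, $\mathcal{R}$ and $\A$ that
refutes $q$. Conversely, if $\mathcal{I}$ is such a model and
$(M_a,m_a)=(\mathcal{I},a^{\mathcal{I}})$, then $\hat U$ maps homomorphically to
$\mathcal{I}$, so $q^*$ has no match in $\hat U$.

There is a number $w$, depending only on $Q$, such that every match of $q^*$
already arises from at most $w$ elements of $U$. Indeed, an identification is
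witnessed by a chain that uses each nominal at most once. A role atom is
witnessed by one fact, or by a path for a transitive role that passes through
each nominal at most once. Between such passes, the path can be shortened to at
most three steps: one in some $M_a$, one in $\A^+$, and one in some $M_b$.

Define the \emph{profile} of $(M,m)$ as the set of conjunctive queries with one
free variable and at most $w+1$ variables that hold at $m$. Whether $q^*$ has a
match in $\hat U$ depends only on $\A$ and on the profiles of the $(M_a,m_a)$.
Take the finitely many realised profiles as marks for elements, and fix a model
for each. Let $\F$ consist of the marked closed Aboxes with at most $w$
individuals for which $q^*$ has a match. A mark-preserving homomorphism between
closed Aboxes induces a homomorphism between their structures $\hat U$. Hence $\A$
is accepted iff it does not entail $q$.
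\end{proof}

We call $\Pi$ \emph{connected} if all of its patterns are connected.

\begin{lemma}\label{lem:connected}
\begin{enumerate}
\item If every connected pattern problem is in \PT or NP-complete, then so is
  every pattern problem.
\item For every connected pattern problem there are a countable closed marked
  structure $\BB$ and a group $G$ of mark-preserving automorphisms of $\BB$ with
  the following properties. The group $G$ has finitely many orbits on $m$-tuples
  for each $m$. No pattern maps to $\BB$. A finite unmarked structure is accepted
  iff it maps homomorphically to $\BB$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A marking avoids a pattern iff it avoids one of its components. So $\Pi$ is a
finite union of connected pattern problems $\Pi_i$, and we may assume that none
is contained in another. Each $\Pi_i$ is closed under disjoint unions and
substructures. For $j\neq i$, choose $\A_j\in\Pi_i\setminus\Pi_j$. Then
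$\A\in\Pi_i$ iff the disjoint union of $\A$ and the $\A_j$ is in $\Pi$. Hence
$\Pi$ is NP-complete if some $\Pi_i$ is, and it is in \PT if all $\Pi_i$ are.

(2) Represent marks by relation symbols, allowing any number of marks on an
element or fact. Consider the finite structures whose closure omits $\F$. This
class is definable in monadic second-order logic, it is closed under disjoint
unions, and its complement is closed under homomorphisms. By a theorem of
Bodirsky, Kn\"auer and Rudolph~\cite{BKR}, every such class consists of the
finite structures that map to some countable $\omega$-categorical structure
$\BB_0$. Let $G$ be the automorphism group of $\BB_0$. To obtain $\BB$, take the
closure of $\BB_0$, keep the elements and markable facts that have a mark, and
select one of their marks for each $G$-orbit.
\end{proof}

If $\BB$ is empty, the problem is trivial. Otherwise, elements that occur in no
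fact do not affect acceptance, so it does not matter whether instances may
contain them.

A \emph{Siggers operation} is an operation satisfying $s(x,y,z,x)=s(y,x,y,z)$. An
algebra is \emph{idempotent} if all its operations satisfy $f(x,\dots,x)=x$. A
\emph{projective factor} of an algebra is a pair of disjoint non-empty sets
$A_0,A_1$, its \emph{blocks}, with the following property. Every term operation
$f$ has a coordinate $i$ such that, for all tuples $t$ over $A_0\cup A_1$, the
element $f(t)$ lies in the same block as $t_i$. We call $i$ the \emph{dictator}
of $f$. A Siggers operation has no dictator.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item A finite idempotent algebra without a Siggers term operation has a
  projective factor~\cite{BJ,Sig,KMM}.
\item If finitely many relations over finitely many finite sorts are preserved by
  a family of Siggers operations, one for each sort, then their CSP is in
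  \PT~\cite{Bul,Zhuk}.
\item For all finite ordered relational structures $A,B$ and every $r$, there is
  a finite ordered structure $C$ such that every $r$-colouring of the induced
  copies of $A$ in $C$ is constant within some induced copy of $B$~\cite{NR}.
\item For every finite set $\Sigma$ and every $r$, there is an $N$ such that every
  $r$-colouring of $\Sigma^N$ is constant on some combinatorial line~\cite{HJ}.
\end{enumerate}
\end{theorem}

The many-sorted form of (2) follows from the one-sorted form by taking the
product of the sorts as the domain.

\section{A Finite Template for Aboxes}

We associate a sequence of finite constraint languages with each connected
pattern problem. If they all have Siggers polymorphisms, the problem is
tractable. Otherwise, one of them can be reduced to the problem on instances
whose solutions are locally well behaved.

\subsection{Complexes and Templates}

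Let $L$ be a finite set of \emph{levels}. A \emph{complex} is a finite simplicial
complex in which every vertex has a level and the vertices of each simplex have
distinct levels. Its simplices, including the empty one, are called \emph{cells}.
The \emph{sort} $\sigma(s)\subseteq L$ of a cell $s$ is its set of levels.
Homomorphisms preserve cells and levels. We write $X[S]$ for the subcomplex of $X$
induced by the vertex set $S$.

\begin{definition}
A \emph{template} $\TT$ has a finite set $D_\sigma$ of \emph{values} for each
$\sigma\subseteq L$, with $|D_\emptyset|=1$. For $\tau\subseteq\sigma$ it has a
\emph{face map} $a\mapsto a|_\tau$ from $D_\sigma$ to $D_\tau$, and these maps
compose like restrictions. A \emph{valuation} of a complex gives each cell $s$ a
value in $D_{\sigma(s)}$, compatibly with the face maps.

The template also has finitely many \emph{constraint types} $(K,\Gamma)$. Here $K$
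is a complex with at most one vertex on each level, and $\Gamma$ is a set of
valuations of $K$. An \emph{instance} is a complex $X$ with constraints, each
consisting of a type $(K,\Gamma)$ and a copy of $K$ in $X$. A \emph{solution} is a
valuation whose restriction to each of these copies is in the respective $\Gamma$.

An $n$-ary \emph{polymorphism} is a family of maps
$f_\sigma:D_\sigma^n\to D_\sigma$ that commutes with the face maps and preserves
every $\Gamma$. It is \emph{Siggers} if every $f_\sigma$ is. Unary polymorphisms
are \emph{endomorphisms}, and bijective endomorphisms are \emph{automorphisms}.
\end{definition}

We say that $X\cup Y$ is a union \emph{over the cell} $s$ if $X\cap Y$ consists
exactly of $s$ and its faces.

\begin{definition}
A class $\V$ of valued complexes is \emph{admissible with radius} $k\geq1$ if the
following hold.
\begin{enumerate}
\item[(V1)] If $Y\in\V$ and there is a value-preserving homomorphism $X\to Y$,
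  then $X\in\V$.
\item[(V2)] A union of two members of $\V$ over a cell is in $\V$.
\item[(V3)] If $X[S]\in\V$ for all $S$ with $|S|\leq k$, then $X\in\V$.
\item[(V4)] Every valued simplex is in $\V$, and so is $(K,\gamma)$ for every
  constraint type $(K,\Gamma)$ and every $\gamma\in\Gamma$.
\end{enumerate}
\end{definition}

Let $p$ be a cell of $X$. Call a set of vertices outside $p$
\emph{$p$-connected} if it induces a connected subcomplex. Splitting small vertex
sets into components, and using (V1)--(V3), gives the following test.
\begin{equation}\label{eq:test}
\text{If $X[S\cup p]\in\V$ for all $p$-connected $S$ with $|S|\leq k$,
then $X\in\V$.}
\end{equation}

\subsection{The Templates of a Pattern Problem}

Fix a connected pattern problem $\Pi$, with $\BB\neq\emptyset$ and $G$ as in
Lemma~\ref{lem:connected}. Let $w$ bound the arities and the number of elements
in a pattern. Let $\Tr$ be the set of transitive symbols, and put $T\leq T'$ if
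$T\sqsubseteq^*T'$ or $T\sqsubseteq^*T'^-$. If $T\leq T'\leq T$, then $T'$ equals
$T$ or $T^-$ in every closed structure, and one of the two declarations is
redundant. We may thus assume that $\leq$ is a partial order. Write
${\uparrow}T=\{T'\mid T\leq T'\}$.

In a closed structure, $a$ and $b$ are in the same \emph{$T$-class} if $a=b$ or
both $T(a,b)$ and $T(b,a)$ hold. The class $[a]_T$ is \emph{proper} if $T(a,a)$
holds. For $T\leq T'$ we have $[a]_T\subseteq[a]_{T'}$, and the second class is
proper if the first is. Elements and proper classes will be the vertices of our
complexes. Their levels record their positions in a linear order.

For $n\geq1$, the template $\TT_n$ has two forms of levels, which make up the set
$L_n$.
\begin{itemize}
\item A level of \emph{kind} $T\in\Tr$ is a pair $(T,h)$ with
  $h:{\uparrow}T\to[n]$. Its \emph{support} is
  $\{(T',h|_{{\uparrow}T'})\mid T\leq T'\}$.
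\item A level of \emph{kind} $0$ is a triple $(0,I,h)$, where $I\subseteq\Tr$ is
  upward closed and $h:\{0\}\cup\Tr\to[n]$. Its support consists of the level
  itself and all $(T,h|_{{\uparrow}T})$ with $T\in I$.
\end{itemize}
The values of $h$ are called \emph{heights}. A cell whose sort is the support of a
level is an \emph{object}. It inherits the kind and the heights of that level. An
object has at most one face that is an object of kind $T$, which we call its
\emph{$T$-face}.

A \emph{realisation} $\rho$ of a complex maps each object of kind $0$ to a
singleton subset of $\BB$, and each object of kind $T$ to a proper $T$-class of
$\BB$. We require that $\rho(y)\subseteq\rho(y')$ whenever $y'\subseteq y$. Let
$D_\sigma$ be the set of $G$-orbits of realisations of the simplex on $\sigma$.
This set is finite, the face maps are given by restriction, and every realisation
induces a valuation.

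Let $F$ be a finite closed structure. A \emph{height function} $\eta$ assigns
distinct positive integers to the elements of $F$ and to the pairs $(T,[a]_T)$,
such that $T(a,b)$ implies $\eta(T,[a]_T)\leq\eta(T,[b]_T)$. One can be found by
topological sorting. The complex $K(F,\eta)$ has as vertices the elements of $F$
and the pairs $(T,[a]_T)$ with $[a]_T$ proper. The level of such a vertex records
the heights $\eta(T',[a]_{T'})$. For an element $a$, it also records
$h(0)=\eta(a)$ and the set $I$ of those $T$ for which $[a]_T$ is proper. Distinct
vertices have distinct levels. Let $\supp(a)$ consist of $a$ and its proper
classes. The cells are the subsets of $\supp(a)$ for elements $a$, and the subsets
of $\supp(a_1)\cup\dots\cup\supp(a_r)$ for facts $R(a_1,\dots,a_r)$.

Every homomorphism $F\to\BB$ induces a realisation of $K(F,\eta)$, and hence a
valuation. Let $\Gamma(F,\eta)$ be the set of these valuations. The constraint
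types of $\TT_n$ are the pairs $(K(F,\eta),\Gamma(F,\eta))$ where $F$ has at most
$w$ elements and $\eta$ has values in $[n]$.

\begin{lemma}\label{lem:easy}
If every $\TT_n$ has a Siggers polymorphism, then $\Pi$ is in \PT.
\end{lemma}

\begin{proof}
A constraint type involves at most $m=w(|\Tr|+1)$ heights. Say that two sorts have
the same \emph{shape} if they differ by an order-preserving renaming of heights.
Their sets of values can then be identified. Take a Siggers polymorphism of
$\TT_n$. Colour each set of at most $m$ heights by the list of its operations on
the sorts that use exactly these heights. The number of colours is independent of
$n$. For large $n$, Ramsey's theorem gives $m$ heights on which the operation
depends only on the shape of the sort. Every constraint type can be renamed into
these heights. So there is one Siggers operation for each shape, and together
they preserve all the relations $\Gamma(F,\eta)$.

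Given $\A$, compute $\A^+$ and a height function $\eta$. Take a variable for each
cell of $K(\A^+,\eta)$. For each induced substructure $F$ of $\A^+$ with at most
$w$ elements, impose $\Gamma(F,\eta)$ on the cells of $K(F,\eta)$. Up to renaming
of heights, only finitely many relations are used. By Theorem~\ref{thm:known}(2),
this instance can be decided in polynomial time.

A homomorphism $\A\to\BB$ yields a solution. Conversely, a solution assigns a
$G$-orbit, and thus a mark, to each element and each markable fact. Every induced
$F$ with at most $w$ elements then has a mark-preserving homomorphism to $\BB$. So
no pattern maps to $\A^+$.
\end{proof}

\begin{lemma}\label{lem:transfer}
For every $n$ there are an admissible class $\V$ for $\TT_n$ and a polynomial-time
map $X\mapsto\A(X)$ from instances of $\TT_n$ to structures such that
\begin{enumerate}
\item if $\A(X)$ is accepted, then $X$ has a solution, and
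\item if $X$ has a solution in $\V$, then $\A(X)$ is accepted.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e$ bound the total number of elements and facts in a pattern, and put
$k=3ne|L_n|$. A valued complex $X$ is in $\V$ if, for all $S$ with $|S|\leq k$, the
valuation of $X[S]$ is induced by a realisation. Conditions (V1), (V3) and (V4)
are immediate. For (V2), take realisations of the two sides of a small induced
subcomplex. Their restrictions to the shared cell lie in the same orbit. After
moving one of them by an element of $G$, they agree there and can be combined.

The elements of $\A(X)$ are the objects of $X$. Whenever $y'$ is the $T$-face of
$y$, including the case $y'=y$, add the \emph{links} $T(y,y')$ and $T(y',y)$. For
each constraint arising from $(F,\eta)$, add the facts of $F$, with each element
$a$ represented by the copy of $\supp(a)$. Every fact of $\A(X)$ lies within a
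single cell of $X$.

(1) Let $g:\A(X)\to\BB$ be a homomorphism. Map an object $y$ to $\{g(y)\}$ or to
$[g(y)]_T$, according to its kind. The links make this a realisation. On the copy
of $K(F,\eta)$ in a constraint, it is induced by a homomorphism $F\to\BB$. So its
valuation is a solution.

(2) We first show that each fact of $\A(X)^+$ follows from at most $3n$ facts of
$\A(X)$. It follows either from a single fact, or from a path of facts whose roles
are subroles of some $T\in\Tr$. Along such a path, the height at $T$ is defined
and never decreases. If it is unchanged in a step, then both ends of the step have
the same $T$-face. For a link this holds because $T$ lies above the kind of the
link. For a constraint it holds because $F$ is closed and $\eta$ is injective. So
each stretch of constant height can be replaced by two links through the common
$T$-face, and at most $3n$ steps remain.

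Now take a solution in $\V$. The value of an object $y$ determines the orbit of
$\rho(y)$. For each such orbit, select a mark that occurs in its members, and give
this mark to $y$. A markable fact lies in a cell whose value determines its
$G$-orbit, and we give it the mark of that orbit.

Suppose that a pattern maps to $\A(X)^+$. The elements and facts of $\A(X)$ needed
to witness this lie in an induced subcomplex with at most $k$ vertices. Take a
realisation $\rho$ that induces its valuation, and choose in each $\rho(y)$ an
element with the mark of $y$. This choice preserves links, by the definition of a
realisation. It preserves the other facts and their marks, since the valuation is
a solution. As $\BB$ is closed, the pattern maps to $\BB$, a contradiction.
\end{proof}

\section{The Hardness Proof}

Throughout this section, $\TT$ is any template without a Siggers polymorphism, and
$\V$ is an admissible class with radius $k$. We show that it is NP-hard to
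distinguish instances with a solution in $\V$ from instances with no solution.

We may assume that every endomorphism of $\TT$ is an automorphism. Otherwise,
choose an endomorphism $e$ with $e\circ e=e$ and smallest possible image, and
restrict all values to this image. Composition with $e$ shows that the restricted
template has no Siggers polymorphism and has the same solvable instances. The
restriction of $\V$ is still admissible. We ignore sorts without values.

A complex is \emph{labelled} if every cell has a label that determines its sort
and the labels of its faces. Homomorphisms between labelled complexes preserve
labels. A complex labelled by $n$-tuples of values has $n$ \emph{coordinate
valuations}, and we call it \emph{valid} if they all lie in $\V$. We regard it as
an instance by imposing $(K,\Gamma)$ on every copy of $K$ on which all $n$
coordinates belong to $\Gamma$. Each coordinate is then a solution, and solutions
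can be pulled back along homomorphisms. A valued complex is the case $n=1$.

\subsection{A Ramsey Lemma}

Let $p$ be a cell of a labelled complex $B$. A \emph{copy of $B$ over $p$} is an
injective homomorphism from $B$ that fixes $p$. A colouring of the cells
containing $p$ is \emph{uniform} on this copy if, within the copy, the colour of
such a cell depends only on its label.

\begin{lemma}\label{lem:ramsey}
Let $\W$ be a class of labelled complexes satisfying (V1)--(V3), let $B\in\W$, and
let $p$ be a cell of $B$. For every $r$ there is a union $C\in\W$ of copies of $B$
over $p$ such that every $r$-colouring of the cells containing $p$ is uniform on
one of these copies.
\end{lemma}

\begin{proof}
Call a complex \emph{$n$-good} if its induced subcomplexes on $p$ and at most $n$
further vertices are in $\W$. We construct $n$-good complexes $C_n$ with the
colouring property. Cells that lie in no copy of $B$ can always be discarded, by
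(V1). By (V3), $C_k$ is then as required.

For $C_0$, view the vertices of $B$ outside $p$ as a relational structure, ordered
first by level. For each cell $s$, put the tuple $s\setminus p$ into a relation
named by the label of $s$ and by $s\cap p$. Cells that contain $p$ and have the
same label induce isomorphic ordered substructures. Apply
Theorem~\ref{thm:known}(3) once for each such label, and let $C_0$ be the union of
the induced copies of $B$, together with $p$. Induced copies agree on their
overlaps, so $C_0$ is a labelled complex. It is clearly $0$-good.

Given $C_n$, we build a sequence of complexes $X$, each with a homomorphism
$\pi:X\to C_n$ under which only $p$ is mapped into $p$. The first is the union
over $p$ of separate copies of $B$, one for each copy in $C_n$. It is in $\W$ by
(V2). We then process in turn each cell $A\supsetneq p$ of $C_n$.

Let $Y=X[\pi^{-1}(A)]$, and let $\Sigma$ be the set of cells of $Y$ that map onto
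$A$. Take $N$ from Theorem~\ref{thm:known}(4). The vertices of the power $Y^N$ are
the $N$-tuples of vertices of $Y$ with a common image in $A$, where constant tuples
from $p$ are identified with the vertices of $p$. Cells are defined
coordinatewise, and are labelled by their images in $A$. The cells that map onto
$A$ correspond to $\Sigma^N$. Each combinatorial line gives an induced embedding
$Y\to Y^N$: place a vertex $x$ in the variable positions, and in each fixed
position place the vertex over $\pi(x)$ of the cell at that position. Obtain $X'$
from $Y^N$ by attaching a fresh copy of $X$ along each of these embeddings. Each
attached copy is induced in $X'$. For every $r$-colouring, all cells over $A$ have
the same colour in one of these copies.

Let $C_{n+1}$ be the last complex in the sequence. Going backwards through the
sequence, we find a copy of the first complex on which the colour of a cell
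containing $p$ depends only on its image in $C_n$. The colouring property of $C_n$
then gives a uniform copy of $B$.

It remains to show that $X'$ is $(n+1)$-good if $X$ is. Let $S$ be a set of at most
$n+1$ vertices outside $p$. If $|\pi(S)|\leq n$, then $X'[S\cup p]$ maps to a member
of $\W$. So assume that $\pi$ is injective on $S$. Let $S_0=S\cap Y^N$, and let
$A_0=\pi(S_0)\cup p$, which is a face of $A$. Partition $S\setminus S_0$ into
non-empty sets $S_1,\dots,S_m$ according to the attached copies of $X$.
\begin{itemize}
\item If $m=0$, then $X'[S\cup p]$ maps to the simplex $A_0$.
\item If $m\geq2$, then it maps to the union over $A_0$ of the complexes
  $C_n[\pi(S_i)\cup A_0]$. Each of these has at most $n$ vertices outside $p$.
\item If $m=1$, let $S'$ be the part of $S$ in the relevant copy of $X$. If $S'=S$,
  we use that $X$ is $(n+1)$-good. Otherwise $|S'|\leq n$, and $X'[S\cup p]$ maps
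  to the union of $C_n[\pi(S')\cup p]$ and the simplex $A_0$ over a common face.
\end{itemize}
In each case, (V1) and (V2) give $X'[S\cup p]\in\W$.
\end{proof}

\subsection{Enforcing Values}

We would like to force prescribed cells to take prescribed values. In general this
is impossible. For example, if the constraints see only the parities of edge values
around triangles, then all values at one vertex can be flipped. We show that such
local symmetries are the only obstacle.

Let $s$ be a set of vertices with distinct levels. Let $e$ be an automorphism of
$\TT$ that is the identity on $D_\tau$ whenever $\sigma(s)\not\subseteq\tau$. The
corresponding \emph{switching at $s$} applies $e$ to the value of each cell
containing $s$, and leaves all other values unchanged. Consider a subcomplex with
at most one vertex on each level. The switching acts on it as $e$ if it contains
the vertices of $s$, and as the identity otherwise. So switchings map solutions to
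solutions, in every instance.

A valued complex $W$ is an \emph{extension} of $\Lambda$ if $\Lambda$ is an induced
valued subcomplex of $W$. The extension is \emph{free} if $X\cup W\in\V$ for every
$X\in\V$ that contains $\Lambda$ as a valued subcomplex and is otherwise disjoint
from $W$.

\begin{lemma}\label{lem:control}
Let $(\Lambda,\lambda)\in\V$, and let $p$ be a cell of $\Lambda$. There is a free
extension $(W,\lambda)$ of $\Lambda$ with the following property. Suppose that a
solution $h$ of $W$ agrees with $\lambda$ on all cells not containing $p$. Then $h$
can be made to agree with $\lambda$ on $\Lambda$ by switchings at sets of vertices
of $\Lambda$ that contain $p$.
\end{lemma}

\begin{proof}
We use induction on the number of levels outside $\sigma(p)$. Call a cell
\emph{correct} if its value agrees with $\lambda$. We first reduce the task to
making some distant cells correct, and then use Lemma~\ref{lem:ramsey}.

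\emph{Moving away from $\Lambda$.} We extend $\Lambda$ in steps, and maintain a set
of \emph{active} cells. Initially these are the cells that properly contain $p$. A
vertex $z\notin p$ is active if $p\cup\{z\}$ is.

The step for a level $\ell\notin\sigma(p)$ treats each vertex $z$ of level $\ell$
that is active before the step. Let $\Lambda_z$ consist of the active cells
containing $z$ and their faces. Attach the free extension $W_z$ that the induction
hypothesis gives for $\Lambda_z$ and $p\cup\{z\}$. The cells containing $z$ cease to
be active. The cells of $W_z$ that properly contain $p$ and do not contain $z$
become active.

This step has the following property.
\begin{quote}
$(*)$ Suppose that, in some solution, the cells that do not properly contain $p$
are correct, and so are the cells active after the step. Then switchings at sets
properly containing $p$ make all cells correct that were active before the step.
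\end{quote}
Indeed, all cells of $W_z$ that do not contain $p\cup\{z\}$ are correct. So
$\Lambda_z$ can be corrected by switchings that change only cells containing $z$.
These do not affect $W_{z'}$ for any other vertex $z'$ treated in the step.

A \emph{round} consists of one step for each level outside $\sigma(p)$. Perform
$k+1$ rounds. The vertices of $\Lambda\setminus p$ have \emph{generation} $0$, and
those created in round $i$ have generation $i$. A vertex that is active at the start
of a round is no longer active at its end, and it never becomes active again. Apart
from $p$, new vertices are attached only to active ones. Hence the generations of
adjacent vertices differ by at most one, and the vertices that are active at the end
have generation $k+1$.

Finally, consider all valued simplices and all $(K,\gamma)$ with $\gamma\in\Gamma$
that contain a cell of sort $\sigma(p)$ with value $\lambda(p)$. Let $E$ be their
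union over $p$, and attach $E$ over $p$. The result $B$ is a free extension of
$\Lambda$, because each $W_z$ is free and (V2) applies to $E$.

\emph{Construction of $W$.} Call the vertices of generation at most $k$
\emph{near}. Label each cell of $B$ by its value and by the set of near vertices in
it. Apply Lemma~\ref{lem:ramsey} to $B$ and $p$, with one colour for each value, in
the class of labelled complexes whose valuation is in $\V$. In the resulting complex
$C$, each copy of a near vertex is named by its label. Obtain $W$ by identifying all
copies of each vertex of $\Lambda$ with that vertex. A cell affected by this has
only near vertices outside $p$. Cells that get merged are therefore copies of the
same cell of $B$, and have the same value. So $W$ is an extension of $\Lambda$.

To see that $W$ is free, take $X\in\V$ containing $\Lambda$, and apply the
test~\eqref{eq:test} to $X\cup W$. If $S$ avoids $X$, then $(X\cup W)[S\cup p]$ is a
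subcomplex of $C$. Otherwise, every vertex of $S\setminus X$ is joined to
$\Lambda\setminus p$ by a path of length less than $k$ that avoids $p$. It is
therefore a copy of a near vertex. Replacing each such vertex by its name gives a
homomorphism to $X\cup B$, which is in $\V$.

\emph{Correcting a solution.} Let $h$ be as in the statement, and pull it back to
$C$. On some copy of $B$, it is uniform. We thus obtain a solution of $B$ that
coincides with $h$ on $\Lambda$, and we again call it $h$. On the cells of $E$
containing $p$, and on the cells active at the end, it has the form
$h(s)=e(\lambda(s))$ for a single map $e$.

This defines $e$ on all values whose face of sort $\sigma(p)$ is $\lambda(p)$. Let
$e$ be the identity on all other values. By the choice of $E$, and because cells not
containing $p$ are correct, $e$ commutes with the face maps and preserves all
constraint types. So $e$ is an endomorphism, and hence an automorphism. It fixes
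$\lambda(p)$, since it fixes all other values of that sort. After switching by
$e^{-1}$ at $p$, the cells active at the end are correct, and so are all cells that
do not properly contain $p$. Applying $(*)$ to the steps in reverse order makes
$\Lambda$ correct. Switchings at sets not contained in $\Lambda$ have no effect on
$\Lambda$, and can be omitted.
\end{proof}

\subsection{Locating the Hardness}

A polymorphism may have different dictators at different vertices of an instance.
Vertices on which the dictator can depend will have to be shared by the whole
reduction. We now determine their levels.

For $P\subseteq L$, let $D^n_\sigma(P)$ consist of those $t\in D_\sigma^n$ for which
$t|_\tau$ is a constant tuple whenever $\tau\subseteq\sigma$ and
$P\not\subseteq\tau$. An $n$-ary \emph{$P$-polymorphism} is a family of maps
$f_\sigma:D^n_\sigma(P)\to D_\sigma$ that commutes with the face maps, satisfies
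$f_\sigma(a,\dots,a)=a$, and preserves each $\Gamma$ wherever it is defined. The
$P$-polymorphisms include the projections and are closed under composition. The
$\emptyset$-polymorphisms are the idempotent polymorphisms. We say that two
$P$-polymorphisms \emph{agree off} a level $v$ if they have the same arity and
coincide on all sorts not containing $v$.

A \emph{fibre} of a sort $c\neq\emptyset$ is a maximal set $\Phi\subseteq D_c$ of
values with the same proper faces. For $P\subseteq c$, the $P$-polymorphisms turn
$\Phi$ into an idempotent algebra $\Phi_P$.

\begin{lemma}\label{lem:pin}
There are a fibre $\Phi\subseteq D_c$, a set $P\subsetneq c$ and a projective factor
$A_0,A_1$ of $\Phi_P$ such that any two $P$-polymorphisms that agree off a level
$v\notin P$ have the same dictator.
\end{lemma}

\begin{proof}
Let $\varphi$ be a homomorphism from an idempotent algebra that has a projective
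factor. If some preimage $\varphi^{-1}(b)$ meets both blocks, then this preimage has
a projective factor. Otherwise the images of the blocks form one. In particular, if
a finite product has a projective factor, then so does one of its components.

By Theorem~\ref{thm:known}(1), the product of all $D_\sigma$, under the idempotent
polymorphisms, has a projective factor. Choose $c$ minimal such that $D_c$ has one.
Applying the observation to the face maps
$D_c\to\prod_{\tau\subsetneq c}D_\tau$ gives a fibre $\Phi$ such that
$\Phi_\emptyset$ has a projective factor.

Choose $P\subseteq c$ maximal such that $\Phi_P$ has a projective factor $A_0,A_1$.
Then $P\neq c$. To see this, order $D_c$ linearly, and let $f(a,a')$ be the argument
with the smaller face of sort $c$, or the first argument if these faces are equal or
do not exist. This is a $c$-polymorphism. It is commutative on $\Phi$, and so has no
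dictator.

Suppose that two $P$-polymorphisms agree off $v\notin P$ and have different
dictators. Then $v\in c$. By identifying variables, we may assume that they are
binary operations $f^0$ and $f^1$, whose dictators are the first and the second
coordinate, respectively. We show that $\Phi_{P\cup\{v\}}$ has no Siggers operation.
By Theorem~\ref{thm:known}(1), this contradicts the maximality of $P$.

Fix $a_0\in A_0$ and $a_1\in A_1$, and let $A=A_0\cup A_1$. For $b\in\{0,1\}$, define
$\mu_b:A\to A$ by $\mu_b(z)=f^1(a_b,z)$. These maps preserve both blocks. Choose a
word $u=x_{b_1}\cdots x_{b_m}$ in the variables $x_0,x_1$ such that
$e=\mu_{b_1}\cdots\mu_{b_m}$ has the smallest possible image. Replacing $u$ by a
power, we may assume that $e^2=e$. Each $e\mu_be$ then permutes $e(A)$, so
$(e\mu_be)^r=e$ for $r=|A|!$.

Take further variables $z_1,\dots,z_4$, and write the word
$(uz_1u)^r\cdots(uz_4u)^r$ as $w_1\cdots w_N$. For $i\leq4$, define
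\[
t_i(x_0,x_1,z_1,\dots,z_4)=
\phi_1\bigl(w_1,\phi_2(w_2,\dots\phi_N(w_N,x_0)\dots)\bigr),
\]
where $\phi_j=f^0$ if $j$ is the first position of $z_i$, and $\phi_j=f^1$ otherwise.
The $t_i$ are $P$-polymorphisms, and they agree off $v$. For $\beta\in\{0,1\}^4$, the
identity $(e\mu_be)^r=e$ gives
\[
t_i(a_0,a_1,a_{\beta_1},\dots,a_{\beta_4})=a'_{\beta_i},
\quad\text{where}\quad
a'_b=e\bigl(f^0(a_b,(e\mu_be)^{r-1}(a_0))\bigr)\in A_b.
\]

Let $g$ be any $4$-ary $(P\cup\{v\})$-polymorphism. For every argument, the values of
$t_1,\dots,t_4$ coincide on each face whose sort does not contain $P\cup\{v\}$. Hence
$g(t_1,\dots,t_4)$ is defined and is a $P$-polymorphism. At the argument displayed
above, its value is $g(a'_{\beta_1},\dots,a'_{\beta_4})$. Its dictator is neither
$x_0$ nor $x_1$, as one sees by taking $\beta$ constant. So there is an $i$ such that
$g(a'_{\beta_1},\dots,a'_{\beta_4})\in A_{\beta_i}$ for all $\beta$. The two sides of
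the Siggers identity have different variables in every position, so $g$ violates this
identity on $\Phi$.
\end{proof}

\subsection{The Reduction}

In \emph{positive 1-in-3 satisfiability}, each clause consists of three distinct
variables, exactly one of which must be true. The problem is NP-complete even if each
variable occurs in at most three clauses~\cite{MR}.

\begin{lemma}\label{lem:hard}
There is a polynomial-time map from such formulas to instances of $\TT$ that sends
satisfiable formulas to instances with a solution in $\V$, and unsatisfiable formulas
to instances with no solution.
\end{lemma}

\begin{proof}
Take $\Phi$, $P$, $A_0$ and $A_1$ from Lemma~\ref{lem:pin}. Let $b$ be the common face
of sort $P$ of the values in $\Phi$, and fix a cell $p$ of sort $P$. An
\emph{$n$-complex} is a complex that contains $p$, has no other vertices on the levels
in $P$, and is labelled by tuples from the sets $D^n_\sigma(P)$, with $p$ labelled
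$(b,\dots,b)$. A cell is \emph{constant} if its label is a constant tuple. The
constant cells form a subcomplex, which includes all cells not containing $p$. A
solution is \emph{exact} if it gives each constant cell the value in its label.

Consider the $n$-complexes that are either a simplex, or the complex $K$ of a
constraint type with all $n$ coordinates in $\Gamma$. Let $F_n$ be their union over
$p$. It is valid by (V2) and (V4). An exact solution that is uniform on a copy of
$F_n$ \emph{defines} an $n$-ary $P$-polymorphism, as follows. On tuples whose face of
sort $P$ is $(b,\dots,b)$, it returns the value of the cells with that label. On all
other tuples it returns the first coordinate. This preserves every constraint type,
because $K$ has at most one cell of sort $P$.

\emph{The gadgets.} We index the coordinates of $2$-complexes by the truth values
$0,1$, and those of $3$-complexes by $1,2,3$. For $i\leq3$, put $\pi_i(j)=1$ if $j=i$,
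and $\pi_i(j)=0$ otherwise. If $Y$ is a $2$-complex, then $Y^i$ is the $3$-complex
obtained by replacing each label $t$ by $(t_{\pi_i(1)},t_{\pi_i(2)},t_{\pi_i(3)})$.

Let $V$ be the valid $2$-complex that Lemma~\ref{lem:ramsey} gives for $F_2$. The
number of colours, specified below, depends only on $\TT$ and $k$. Let $C$ be the valid
$3$-complex that the lemma gives for the union over $p$ of $F_3$, $V^1$, $V^2$ and
$V^3$, with one colour for each value.

A \emph{tube} is the following $2$-complex. Its vertices are those of $p$ and the pairs
$(y,j)$, where $y$ is a vertex of $V\setminus p$ and $0\leq j\leq k+1$. Call a map
$\phi:L\setminus P\to\{0,\dots,k+1\}$ \emph{narrow} if any two of its values differ by
at most one. Such a map gives a copy $\iota_\phi$ of $V$ over $p$, which sends a vertex
$y$ of level $\ell$ to $(y,\phi(\ell))$. The tube is the union of these copies. Its
\emph{layer} $j$ is the copy for the constant map $j$. The tube retracts onto each of
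its layers.

\emph{The instance.} Take a copy $V_x$ of $V$ for each variable $x$, and a copy
$C_\alpha$ of $C$ for each clause $\alpha=(x_1,x_2,x_3)$. For each $i$ and each copy of
$V^i$ in $C_\alpha$, add a tube. Identify its layer $0$ with $V_{x_i}$, and its layer
$k+1$ with that copy of $V^i$. All these pieces share $p$. Call the resulting complex
$X$.

Let $X_\alpha$ consist of $C_\alpha$, its tubes, and the three $V_{x_i}$. After
relabelling by the maps $\pi_i$, it is a $3$-complex, and hence an instance. Let
$\Lambda_\alpha$ be its valued subcomplex of constant cells. The first part of the next
paragraph, applied to the formula with the single clause $\alpha$, shows that
$\Lambda_\alpha\in\V$. Attach the free extension $W_\alpha$ that
Lemma~\ref{lem:control} gives for $\Lambda_\alpha$ and the empty cell. The output is
the union of the instances $X_\alpha$ and $W_\alpha$. These are the same for every
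clause, up to isomorphism, so the construction takes polynomial time.

\emph{Satisfiable formulas.} Take a satisfying assignment. On $V_x$ and its tubes, use
the coordinate given by the truth value of $x$. On $C_\alpha$, use the coordinate $j$
for which $x_j$ is true. These choices agree on overlaps, and they give a coordinate
valuation on each $X_\alpha$. A $p$-connected set of at most $k$ vertices meets at most
one of the complexes $V_x$ and $C_\alpha$, since the tubes have length $k+1$. By
retracting tubes, we can map it, together with $p$, into one such complex. So $X\in\V$
by~\eqref{eq:test}.

Now give each $W_\alpha$ its intended valuation. The result is a solution, and it is in
$\V$ because the extensions are free.

\emph{Solvable instances.} Let $h$ be a solution. For each clause $\alpha$,
Lemma~\ref{lem:control} gives a product $g_\alpha$ of switchings such that
$h_\alpha=g_\alpha h$ is an exact solution of $X_\alpha$. Choose a copy of
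$F_3\cup V^1\cup V^2\cup V^3$ in $C_\alpha$ on which $h_\alpha$ is uniform. It defines a
ternary $P$-polymorphism $f_\alpha$, with some dictator $j_\alpha$. For each $i$, select
the tube that ends in the chosen copy of $V^i$.

We claim that, if $x$ is the $i$-th variable of $\alpha$, then $\pi_i(j_\alpha)$ depends
only on $x$. Taking this as the truth value of $x$ then satisfies the formula.

Fix $x$. Colour each cell $s\supseteq p$ of $V_x$ by recording, for each of the at most
three clauses $\alpha$ containing $x$,
\begin{itemize}
\item the values $h_\alpha(\iota_\phi(s))$ in the selected tube, for all narrow $\phi$,
  and
\item the permutation of $D_{\sigma(s)}$ by which $g_\alpha$ acts at $s$.
\end{itemize}
The number of possible colours depends only on $\TT$ and $k$, and this is the number used
to construct $V$. So the colouring is uniform on a copy of $F_2$. On this copy, each
$h_\alpha\circ\iota_\phi$ defines a binary $P$-polymorphism $f_\alpha^\phi$.

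If two narrow maps differ only at the level $v$, their polymorphisms agree off $v$. By
Lemma~\ref{lem:pin}, they have the same dictator. We can pass from the constant map $0$
to the constant map $k+1$ by such changes. At layer $k+1$, the operation on $\Phi$ is
$(t_0,t_1)\mapsto f_\alpha(t_{\pi_i(1)},t_{\pi_i(2)},t_{\pi_i(3)})$. Hence the operation
$f_\alpha^0$ at layer $0$ has the dictator $\pi_i(j_\alpha)$.

It remains to compare $f_\alpha^0$ and $f_\beta^0$ for two clauses $\alpha,\beta$
containing $x$. On the uniform copy of $F_2$, the product $g_\beta g_\alpha^{-1}$ acts at
each cell containing $p$ by a permutation $e_t$ that depends only on the label $t$ of the
cell. Thus
\[
f_\beta^0(t)=e_t(f_\alpha^0(t)).
\]
Define $H(t_0,t_1,y)=e_{(t_0,t_1)}(y)$ on the triples in $D^3_\sigma(P)$ whose face of
sort $P$ is $(b,b,b)$. On all other triples, let $H$ return the first coordinate. The
product $g_\beta g_\alpha^{-1}$ acts as an automorphism of $\TT$ on each simplex and each
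constraint of $F_2$. It also fixes the value in the label of each constant cell, because
$h_\alpha$ and $h_\beta$ are both exact. It follows that $H$ is a $P$-polymorphism.

Let $A=A_0\cup A_1$ and $t\in A^2$. The map $y\mapsto H(t_0,t_1,y)$ is injective and sends
$A$ into $A$, so its image meets both blocks. The dictator of $H$ must therefore be $y$.
So $f_\beta^0(t)$ and $f_\alpha^0(t)$ always lie in the same block, and the two operations
have the same dictator. This proves the claim.
\end{proof}

Let $\Pi$ be a connected pattern problem. If all its templates $\TT_n$ have Siggers
polymorphisms, it is in \PT by Lemma~\ref{lem:easy}. Otherwise it is NP-hard by
Lemmas~\ref{lem:transfer} and~\ref{lem:hard}. Lemma~\ref{lem:connected} extends this to
all pattern problems, and Lemma~\ref{lem:omq} transfers it to \shoi. Finally, GMSNP has
the same expressive power as MMSNP$_2$, and Boolean UCQs under guarded or guarded negation
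ontologies define complements of GMSNP problems~\cite{BCLW}. We have proved the following
theorem.

\begin{theorem}\label{thm:main}
Every pattern problem is in \PT or NP-complete. In particular:
\begin{enumerate}
\item For every \shoi terminology, role hierarchy and UCQ, the evaluation problem is in
  \PT or coNP-complete.
\item Every problem in GMSNP, or equivalently in MMSNP$_2$, is in \PT or NP-complete.
\item For every ontology in the guarded or guarded negation fragment and every Boolean
  UCQ, the evaluation problem is in \PT or coNP-complete.
\end{enumerate}
\end{theorem}

\section{Conclusion}

Transitive roles, inverse roles, role hierarchies and nominals do not give rise to Abox
reasoning problems of intermediate complexity, and neither do guarded ontologies over
relations of higher arity. For the logics between $\mathcal{ALC}$ and \shiq, this
complements the negative result of~\cite{LW}: every logic in this range without counting
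has a dichotomy. The proof also shows that one method suffices in all tractable cases.
After computing the closure of the Abox, it is enough to solve a fixed number of tractable
finite CSPs.

We have not shown that the criterion separating the two cases is decidable, since the
structure $\BB$ is used non-constructively. The theorem for \shoi also assumes that every
role may occur in the Abox, and it does not cover complex role inclusions or regular path
queries. With the latter, the paths that a query follows can depend on the marking, so the
heights used in Section~3 can no longer be computed from the Abox alone.

\end{document}
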